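\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
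\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Otop}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\longto}{\longrightarrow}

\title[The associative realization problem]
{The associative realization problem for families of formal groups,
and Calabi--Yau spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{55P43 (primary), 55N22, 14L05, 14J32 (secondary)}

\begin{document}

\begin{abstract}
We lift the presheaf of Landweber exact homology theories on a smooth,
tame, quasi-projective Deligne--Mumford stack of relative dimension~$d$
to a sheaf of associative ring spectra, provided that the height strata
are smooth of the expected codimension and the primes $p \le d$ are
inverted.  The conclusion fails in dimension $d = p+1$, for each $p\ge5$.
The theorem applies to the finite height moduli of Calabi--Yau
hypersurfaces of every dimension.  The obstruction groups are found by
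linearizing the right unit $\eta_R$ in moving coordinates.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cM$ be the moduli stack of (commutative, $1$-dimensional) formal
groups, and let $\omega$ be its line bundle of invariant differentials.
The periodic complex bordism groups $MP_t(Y)$ of a spectrum~$Y$ define
quasi-coherent sheaves $\cF_t(Y)$ on~$\cM$.  If $g \colon X \to \cM$ is a
flat morphism from a Deligne--Mumford stack, then for each affine
scheme~$U$ \'etale over~$X$ the formula
$$
E(U)_*(Y) = H^0(U, g^* \cF_*(Y))
$$
defines a multiplicative homology theory, see \cite{Lan76}
and~\cite{Goe09}.  By an \emph{associative realization} of~$g$ we mean a
sheaf $\Otop$ of associative ($E_1$) ring spectra on the \'etale site
of~$X$, with isomorphisms of multiplicative homology theories
$$
\pi_*(\Otop(U) \wedge Y) \cong E(U)_*(Y)
$$
that are natural in the affine scheme~$U$.  Unlike a presheaf of homology
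theories, such a sheaf has a ring spectrum of global sections, and a
descent spectral sequence
\begin{equation} \label{eq:descent}
E_2^{s,2t} = H^s(X, \omega^t) \Longrightarrow \pi_{2t-s} \Otop(X) \,.
\end{equation}

The question of which families~$g$ can be rigidified is known as the
realization problem, see Goerss \cite[\S3]{Goe09} and Lawson
\cite[\S6]{Law09}.  Goerss asks for $E_\infty$ ring spectra.  In that form
there can be no general existence theorem, even for curves and at
arbitrarily large primes (Remark~\ref{rem:Einfty}).  In this paper we
prove such a theorem for associative ring spectra.  It applies to the
morphisms~$g$ that are \emph{regular}, meaning that the height is
everywhere finite and that in each characteristic the locus of
height~$h$ is smooth of codimension~$h-1$.

In Section~\ref{sec:moving} we recall the idea on which the paper rests.
Rognes \cite{Rog20} showed that the $\sigma$-operator on $\pi_* THH(MU)$
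is the linearization of the right unit~$\eta_R$, and that in moving
coordinates it takes the logarithmic coefficients~$m_n$ to an integral
basis $\lambda_n = \sigma(m_n)$.  We extend his formula to non-strict
isomorphisms, and determine the leading terms of~$\sigma$ at a point of
finite height.

In Section~\ref{sec:hh} we use this to calculate the Hochschild homology
of~$X$ over~$\cM$.  If $X$ has relative dimension~$d$, it is the exterior
algebra on the lattice spanned by the $1$-forms on~$X$ and the
classes~$\lambda_n$.  This lattice is not coherent, but it is a countable
union of vector bundles of rank~$d+1$.

In Sections~\ref{sec:towers} and~\ref{sec:sheaf} we deform the structure
sheaf along a Postnikov tower.  By the preceding calculation only
finitely many obstruction groups can be nonzero, and Adams operations
take us past those stages.  The outcome is the following.

\begin{theorem} \label{thm:main}
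Let $X$ be a separated Deligne--Mumford stack that is of finite type and
smooth of relative dimension~$d$ over a subring $\Lambda \subset \bQ$.
Suppose that $H^s(X, -)$ vanishes on quasi-coherent sheaves for $s > c$,
and that each prime~$p$ with $2p \le c+d+1$ is invertible in~$\Lambda$.
Then every regular morphism $g \colon X \to \cM$ has an associative
realization.

In particular, this holds if $X$ is tame, its coarse space is
quasi-projective, and $d!$ is invertible in~$\Lambda$.
\end{theorem}

Here tame means that the orders of the stabilizer groups are prime to the
residue characteristics.  No $p$-divisible group or power operation is
assumed to exist, and no completion is needed.  If the primes with
$2p \le c+d+2$ are invertible there is a preferred realization, which
admits Adams operations (Proposition~\ref{prop:preferred}).

In Section~\ref{sec:cy} we differentiate the logarithmic coefficients
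once more, now to prove regularity for the Artin--Mazur formal groups
\cite{AM77} of Calabi--Yau hypersurfaces.

\begin{theorem} \label{thm:cy}
Let $N\ge3$, let $d = \binom{2N+1}{N} - (N+1)^2$, and let $p > d$ be a
prime.  Let $\cH$ be the moduli stack over~$\bZ_{(p)}$ of smooth
hypersurfaces of degree $N+1$ in~$\bP^N$, with the points of
characteristic~$p$ and infinite height removed.  Then the Artin--Mazur
formal group $\cH \to \cM$ has an associative realization.
\end{theorem}

For example, for each $p \ge 103$ we get a ring spectrum that stands to
quintic threefolds as $TMF$ stands to elliptic curves, with homotopy
groups calculated by~\eqref{eq:descent}.  In Section~\ref{sec:non} we
show that the bound in Theorem~\ref{thm:main} can be improved by at most
one dimension.

\begin{theorem} \label{thm:sharp}
For each prime $p\ge5$ there is a smooth, separated, tame
Deligne--Mumford stack~$X$ of relative dimension $p+1$ over~$\bZ_{(p)}$,
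with quasi-projective coarse space, and a regular morphism $X \to \cM$
that has no associative realization.
\end{theorem}

We do not decide the case $d = p$, and we say nothing about flat
morphisms that are not regular.

Associative structures on individual complex oriented spectra go back to
Robinson \cite{Rob89}, and were obtained for regular quotients of even
commutative ring spectra by Angeltveit \cite{Ang08}.  For families,
Hopkins and Miller first treated Lubin--Tate spectra as associative ring
spectra \cite{Rez98}.  Their theorem was refined to $E_\infty$ ring
spectra in \cite{GH04}, extended to elliptic curves, and generalized by
Lurie to stacks that are formally \'etale over a moduli stack of
$p$-divisible groups, see \cite{Goe09} and~\cite{BL10}.  Beyond these
cases, Szymik showed that the finite height moduli of polarized K3
surfaces give Landweber exact theories \cite{Szy10}, and constructed
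$E_\infty$ structures on formal neighborhoods of ordinary points
\cite{Szy}.  Explicit K3 spectra appear in~\cite{Pro}, and the height
strata for K3 surfaces were analyzed in~\cite{GK00}.

The algebraicity theorems of Pstr\k{a}gowski \cite{Pst21} and Barkan
\cite{Bar} apply to arbitrary families of bounded height.  They require
$p$ to be large compared to the square of the height, and compare
truncated homotopy categories, so at a given prime they account for
finitely many coherence conditions.  Our obstruction theory is that of
Goerss and Hopkins, in essentially the form given to it in~\cite{PV22}.
The use of Adams operations is an integral version of the familiar
sparseness argument.  For Johnson--Wilson theory, a calculation related
to that in Section~\ref{sec:hh} was made one height at a time by Ausoni
and Richter \cite{AR20}.

\section{Moving coordinates and the right unit}
\label{sec:moving}

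\subsection{Isomorphisms of formal group laws}
Let $L = \bZ[x_n \mid n\ge1]$ be the Lazard ring, and let
$\log_F(z) = \sum_{n\ge0} m_n z^{n+1}$ be the logarithm of the universal
formal group law~$F$, with $m_0 = 1$.  By Lazard's theorem
\cite[App.~A2]{Rav86}, the subring $\bZ[x_1, \dots, x_n]$ classifies
$(n+1)$-buds, i.e., formal group laws modulo degree~$n+2$, and
\begin{equation} \label{eq:xn}
x_n = \pm d_n m_n + (\text{a polynomial in $m_1, \dots, m_{n-1}$}) \,.
\end{equation}
Here $d_n = p$ if $n+1$ is a power of a prime~$p$, and $d_n = 1$
otherwise.  Given~$p$, let $v_i \in L$ be the coefficient of~$z^{p^i}$ in
the $p$-series $[p]_F(z)$.  It is congruent to $(p - p^{p^i}) m_{p^i-1}$
modulo decomposables, so after localization at~$p$ it can replace the
generator $x_{p^i-1}$.

Each invertible power series has a unique expression in moving
coordinates
$$
\phi(z) = {\sum_{n\ge0}}^F c_n z^{n+1} \,,
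$$
with $c_0$ a unit, and is an isomorphism $F' \to F$ for a unique formal
group law~$F'$.  Hence $\cM$ is presented by the Hopf algebroid $(L, W)$,
where $W = L[c_0^{\pm1}, c_1, c_2, \dots]$ and $\eta_R \colon L \to W$
classifies~$F'$.  Comparing coefficients in
$c_0 \log_{F'}(z) = \log_F \phi(z) = \sum_j \log_F(c_j z^{j+1})$ we get
\begin{equation} \label{eq:etaR}
c_0 \, \eta_R(m_n) = \sum_{(i+1)(j+1) = n+1} m_i c_j^{i+1} \,.
\end{equation}
For $c_0 = 1$ this is the formula of \cite[\S2]{Rog20}.  It shows that
$\eta_R(x_n)$ only involves $c_0, \dots, c_n$.

Let $J \subset W$ be the augmentation ideal.  Then $J/J^2$ is the free
$L$-module on $\lambda_0 = [c_0 - 1]$ and $\lambda_n = [c_n]$ for
$n\ge1$, and
$$
\sigma(x) = [\eta_R(x) - x]
$$
defines a derivation $\sigma \colon L \to J/J^2$.  The terms
in~\eqref{eq:etaR} with $i, j \ge 1$ lie in $J^2 \otimes \bQ$, so
\begin{equation} \label{eq:sigma}
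\sigma(m_n) = \lambda_n + n m_n \lambda_0
\end{equation}
for $n\ge1$.  Setting $\lambda_0 = 0$ recovers the $\sigma$-operator of
\cite[\S5]{Rog20}.  For instance, with $x_1 = -2m_1$ and
$x_2 = 4m_1^2 - 3m_2$,
\begin{align*}
\sigma(x_1) &= x_1 \lambda_0 - 2 \lambda_1 \\
\sigma(x_2) &= 2 x_2 \lambda_0 - 4 x_1 \lambda_1 - 3 \lambda_2 \,.
\end{align*}

\subsection{Leading terms}
Let $L \to k$ be a homomorphism to a field.  The \emph{leading index} of
a nonzero vector in $k \otimes_L J/J^2$ is the largest~$n$ such that
$\lambda_n$ has a nonzero coefficient.

\begin{lemma} \label{lem:leading}
The following hold in $k \otimes_L J/J^2$.
\begin{enumerate}
\item If $d_n \ne 0$ in~$k$, then $\sigma(x_n)$ has leading index~$n$.
\item If $k$ has characteristic~$p$ and the formal group law over~$k$ has
finite height~$h$, then $\sigma(v_i) = 0$ for $1 \le i < h$, and
$\sigma(v_{h+j})$ has leading index $p^j - 1$ for $j\ge0$.
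\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:xn} and~\eqref{eq:sigma}, $\sigma(x_n)$ is the sum of
$\pm d_n \lambda_n$ and terms of lower index.  This holds rationally,
hence also in the free $L$-module $J/J^2$, and gives the first claim.

To find the coefficient of~$\lambda_n$ in $\sigma(v_i)$, for $n\ge0$, we
work over $k[\epsilon]/(\epsilon^2)$ and add~$\epsilon$ to the
coordinate~$c_n$ of the identity isomorphism.  Then
$\phi(z) = z + \epsilon(z^{n+1} + \cdots)$.  Since $[p]_F(z)$ is a power
series in~$z^p$, and $\phi(z)^p = z^p$, we have
$$
[p]_{F'}(z) = \phi^{-1}([p]_F(\phi(z))) = \phi^{-1}([p]_F(z))
= [p]_F(z) - \epsilon \bigl( v_h^{n+1} z^{(n+1)p^h} + \cdots \bigr) \,.
$$
The coefficient in question is therefore zero if $p^i < (n+1) p^h$, and
is $-v_h^{n+1} \ne 0$ if $p^i = (n+1) p^h$.
\end{proof}

\section{Hochschild homology over the moduli stack}
\label{sec:hh}

Until the end of Section~\ref{sec:sheaf}, $X$ is a separated
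Deligne--Mumford stack, of finite type and smooth of relative
dimension~$d$ over $\Lambda \subset \bQ$, with quasi-coherent
cohomological dimension at most~$c$.  We write $\cU$ for the category of
affine schemes \'etale over~$X$.

\begin{definition}
A morphism $g \colon X \to \cM$ is \emph{regular} if, at each point~$x$
of positive characteristic~$p$, the formal group has finite height~$h$
and $dv_1, \dots, dv_{h-1}$ are linearly independent in
$\Omega^1_{X/\Lambda} \otimes k(x)$.
\end{definition}

Equivalently, the invariant ideal $(p, v_1, \dots, v_{h-1})$ cuts out a
substack of $X \otimes \bF_p$ that is smooth of codimension~$h-1$ at~$x$.
The condition is thus independent of the local coordinate and of the
choice of generators~$v_i$.  It implies that $(p, v_1, v_2, \dots)$ acts
regularly, so a regular morphism is flat by Landweber's criterion
\cite{Lan76}, \cite[\S2]{Goe09}.  We now fix a regular morphism~$g$.

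The diagonal of~$\cM$ is affine.  Hence for $U = \Spec R$ in~$\cU$ the
morphism $U \to \cM$ is affine, and $U \times_{\cM} U = \Spec Q(U)$.  The
ring $Q(U)$ classifies pairs of points of~$U$ together with an
isomorphism between their formal groups.  It is the colimit of the rings
$Q_n(U)$ that classify pairs of points together with an isomorphism
between their $(n+1)$-buds.  The identity isomorphisms define
augmentations of these rings to~$R$.  Let $\Omega_g(U)$ and
$\Omega_{g,n}(U)$ be the respective conormal modules.

If $U' \to U$ is a morphism in~$\cU$, then $Q(U) \to Q(U')$ is \'etale,
and the identity section~$U'$ is open and closed in the preimage
$U' \times_U U'$ of the identity section~$U$.  The same holds for~$Q_n$.
It follows that $\Omega_g$, $\Omega_{g,n}$ and
$U \mapsto \Tor_i^{Q(U)}(R, R)$ are quasi-coherent sheaves on~$X$.

\begin{proposition} \label{prop:hh}
Each $\Omega_{g,n}$ is a vector bundle of rank~$d+1$, the
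sheaf~$\Omega_g$ is their colimit, and there are natural isomorphisms
$$
\Tor_i^{Q(U)}(R, R) \cong \Omega_g^i(U) \,,
\qquad\text{where}\quad \Omega_g^i = \textstyle\bigwedge^i \Omega_g \,.
$$
In particular, these groups vanish for $i > d+1$.
\end{proposition}

\begin{proof}
The claims are local, so we may choose a coordinate, classified by
$\theta \colon L \to R$.  Then
$$
Q_n(U) = (R \otimes R)[c_0^{\pm1}, c_1, \dots, c_n] / (r_1, \dots, r_n)
\,, \qquad r_k = \eta_R(x_k) - 1 \otimes \theta(x_k) \,,
$$
where the coefficients of $\eta_R(x_k)$ are mapped to the left hand copy
of~$R$.  Before the relations are imposed, this ring is smooth of
relative dimension $d+n+1$ over that copy of~$R$, and its identity
section has conormal module
$\Omega^1_{R/\Lambda} \oplus R\{\lambda_0, \dots, \lambda_n\}$.  The class
of~$r_k$ in this module is
\begin{equation} \label{eq:rows}
\sigma(x_k) - d\theta(x_k) \,.
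\end{equation}

We claim that these $n$ classes are linearly independent at each point
of~$U$.  In characteristic zero this is clear from
Lemma~\ref{lem:leading}(1).  At a point of characteristic~$p$ and
height~$h$ we may replace each $x_{p^i-1}$ by~$v_i$, since
$\sigma - d\theta$ is a derivation.  The classes that belong to the
$x_k$ with $k+1$ not a power of~$p$, and to the~$v_i$ with $i \ge h$, have
$\lambda$-components with pairwise distinct leading indices, by
Lemma~\ref{lem:leading}.  The remaining classes are the $-d\theta(v_i)$
with $i < h$, which are independent by regularity.  This proves the claim.

By the Jacobian criterion, $Q_n(U)$ is smooth over~$R$ of relative
dimension~$d+1$ along the identity section.  Hence $\Omega_{g,n}(U)$ is
projective of rank~$d+1$, the section is a regular immersion, and the
algebra $\Tor_*^{Q_n(U)}(R, R)$ is exterior on
$\Tor_1 = \Omega_{g,n}(U)$.  Now pass to the colimit over~$n$.
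\end{proof}

\begin{remark}
By~\eqref{eq:sigma} and~\eqref{eq:rows}, $\Omega_g(U)$ is the lattice in
$(\Omega^1_{R/\Lambda} \oplus R \lambda_0) \otimes \bQ$ spanned by
$\Omega^1_{R/\Lambda}$, $\lambda_0$ and the classes
$\lambda_n = dm_n - n m_n \lambda_0$.  For the multiplicative group
over~$\bZ$ we have $m_n = \pm 1/(n+1)$, so that
$\Omega_g = \bQ \lambda_0$.
\end{remark}

We write $\QCoh(-)$ for the stable $\infty$-category of quasi-coherent
complexes, and $\map$ for mapping spectra.

\begin{lemma} \label{lem:ext}
For all $i$ and~$j$, the homotopy of
$\map_{\QCoh(X)}(\Omega_g^i, \omega^j)$ is concentrated in degrees
$-c-1 \le * \le 0$.
\end{lemma}

\begin{proof}
This spectrum is the sequential limit over~$n$ of the derived global
sections of the vector bundles
$(\bigwedge^i \Omega_{g,n})^\vee \otimes \omega^j$.  These have homotopy
in degrees $-c \le * \le 0$, and the Milnor sequence gives the result.
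\end{proof}

\section{Postnikov towers and Adams operations}
\label{sec:towers}

\subsection{Lifting algebras}
Let $A^\bullet = A^\bullet_\infty$ be the cosimplicial $E_\infty$ ring
spectrum
$$
[q] \mapsto A^q = \tau_{\ge0}(MP^{\wedge q+1}) \,,
$$
and let $A_j^\bullet = \tau_{\le 2j} A^\bullet$.  Then
$\Spec \pi_0 A^\bullet$ is the \v{C}ech nerve of $\Spec L \to \cM$, the
modules $\pi_{2j} A^\bullet$ represent~$\omega^j$ for $j\ge0$, and the odd
homotopy groups vanish.  For $0 \le j \le \infty$ let
$$
\cC_j = \Tot \Mod(A_j^\bullet)_{\ge0}
$$
be the symmetric monoidal $\infty$-category of connective descent data.
Thus $\cC_0 = \QCoh(\cM)_{\ge0}$, and $\cC_\infty \simeq \lim_j \cC_j$ by
\cite[Prop.~19.2.1.5]{SAG}.  We write $\Alg$ for associative algebras.

Let $\cK$ be a small category, and let $B$ be a $\cK$-diagram of flat
quasi-coherent algebras on~$\cM$.  We view $B$ as an algebra in
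$\Fun(\cK, \QCoh(\cM))$, with the pointwise tensor product and
$t$-structure.  Its associative cotangent complex~$L_B$ is the fiber of
the product $B \otimes B \to B$.  Let
$$
D_j(B) = \map_{B \otimes B^{op}}(L_B, B \otimes \omega^j) \,.
$$
The following lemma is standard, compare \cite{PV22}.

\begin{lemma} \label{lem:lift}
Let $j\ge1$, and let $B_{j-1} \colon \cK \to \Alg(\cC_{j-1})$ be a lift
of~$B$.  There is a point $o$ in $\Omega^\infty \Sigma^{2j+2} D_j(B)$
such that the space of lifts of $B_{j-1}$ to $\Alg(\cC_j)$ is equivalent
to the space of paths from~$o$ to~$0$.
\end{lemma}

\begin{proof}
Let $A' = A_0^\bullet \oplus \Sigma^{2j+1} \omega^j$ be the trivial
square-zero extension.  By \cite[\S7.4.1]{HA}, applied to cosimplicial
spectra, there is a map $\delta \colon A_{j-1}^\bullet \to A'$
over~$A_0^\bullet$ such that $A_j^\bullet$ is the pullback of~$\delta$
and the zero section $A_0^\bullet \to A'$.  Both maps are surjective
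on~$\pi_0$, so the categories of connective modules also form a pullback
\cite[Thm.~16.2.0.2]{SAG}.  This remains true after passing to
totalizations, algebras and $\cK$-diagrams.

Let $B'$ be the base change of $B_{j-1}$ along~$\delta$.  A lift of
$B_{j-1}$ is then the same as an equivalence of $A'$-algebras
$A' \otimes B \to B'$ that reduces to the identity of~$B$.  Any map with
this reduction is an equivalence, by connectivity.  By adjunction, the
space of lifts is therefore the space of $A_0^\bullet$-algebra sections
of $B' \to B$.  The fiber of this map is
$\Sigma^{2j+1} B \otimes \omega^j$, which is concentrated in a single
positive degree.  By \cite[\S7.4.1]{HA} again, $B' \to B$ is the
square-zero extension classified by a map
$o \colon L_B \to \Sigma^{2j+2} B \otimes \omega^j$, and its sections
correspond to the null-homotopies of~$o$.
\end{proof}

\subsection{The obstruction groups}
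We apply this with $\cK = \cU^{op}$ and
$$
B(U) = (U \to \cM)_* \cO_U \,.
$$
The group $\Gamma = \Lambda^\times$ acts on each formal group over a
$\Lambda$-algebra, by the automorphisms~$[\gamma]$.  It therefore acts on
$U$ as an object over~$\cM$, by the identity on the underlying scheme
and by $[\gamma]$ on the formal group.  These Adams operations extend $B$
to a diagram $\tilde B$ indexed by $\cU^{op} \times B\Gamma$.

\begin{proposition} \label{prop:vanish}
Let $j\ge1$.
\begin{enumerate}
\item $\pi_{-s} D_j(B) = 0$ for $s > c+d+1$.
\item If $(j+1)!$ is invertible in~$\Lambda$, then
$D_j(\tilde B) \simeq 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $B$ is commutative, $D_j(B) \simeq \map_B(H, B \otimes \omega^j)$,
where $H$ is the fiber of $B \to B \otimes_{B \otimes B} B$.  Since each
$U \to \cM$ is affine, $B$-modules in $\Fun(\cU^{op}, \QCoh(\cM))$ are the
same as presheaves of complexes of $\cO$-modules on~$\cU$, and $\QCoh(X)$
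is the full subcategory of those with quasi-coherent homotopy presheaves.
By flatness, $B(U) \otimes B(U)$ corresponds to the ring $Q(U)$.  Hence
Proposition~\ref{prop:hh} shows that $H$ lies in $\QCoh(X)$, with
$\pi_{i-1} H = \Omega_g^i$ for $1 \le i \le d+1$ and no other homotopy.
Its Postnikov tower gives a finite filtration of $D_j(B)$ with quotients
\begin{equation} \label{eq:layers}
\Sigma^{1-i} \map_{\QCoh(X)}(\Omega_g^i, \omega^j) \,,
\qquad 1 \le i \le d+1 \,.
\end{equation}
The first claim now follows from Lemma~\ref{lem:ext}.

Since $\Gamma$ acts trivially on the underlying schemes, $\tilde B$-modules
are presheaves as above with a $\Gamma$-action.  Hence $D_j(\tilde B)$ has
a finite filtration whose quotients are the $\Gamma$-homotopy fixed
points of the spectra~\eqref{eq:layers}.  The action on
$U \times_{\cM} U$ conjugates an isomorphism of formal groups
by~$[\gamma]$, and is therefore trivial.  So $\Gamma$ acts trivially
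on~$\Omega_g^i$.  On the pullback of~$\omega^j$ the element $\gamma$ acts
as multiplication by~$\gamma^j$ (or its inverse, depending on
conventions), and hence it acts in the same way on each homotopy
group~$P$ of~\eqref{eq:layers}.

As $\Gamma$ is abelian, it follows that the $\Lambda$-module
$H^*(\Gamma; P)$ is annihilated by all of the elements $\gamma^j - 1$.
These generate the unit ideal.  Indeed, the units $1, 2, \dots, j+1$
remain distinct modulo any maximal ideal of~$\Lambda$, so they cannot all
be roots of a polynomial of degree~$j$.  Thus $H^*(\Gamma; P) = 0$.  The
spectra~\eqref{eq:layers} have only finitely many nonzero homotopy
groups, so their homotopy fixed points vanish.
\end{proof}

\section{The sheaf of ring spectra}
\label{sec:sheaf}

\begin{proposition} \label{prop:tot}
Each lift $B_\infty \colon \cU^{op} \to \Alg(\cC_\infty)$ of~$B$
determines an associative realization of~$g$.
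\end{proposition}

\begin{proof}
The $A^q$-module $B_\infty^q(U)$ is connective and has flat reduction
to $\pi_0 A^q$, so it is flat \cite[Thm.~7.2.2.15]{HA}.  Define
$$
P^q(U) = MP^{\wedge q+1} \wedge_{A^q} B_\infty^q(U)
\qquad\text{and}\qquad
\Otop(U) = \Tot P^\bullet(U) \,.
$$
This is a presheaf of associative ring spectra on~$\cU$.  For any
spectrum~$Y$, flatness gives
$$
\pi_*(P^q(U) \wedge Y) \cong
\pi_0 B_\infty^q(U) \otimes_{\pi_0 A^q} \pi_*(MP^{\wedge q+1} \wedge Y) \,.
$$
As $q$ varies, this is the Amitsur complex of $g^* \cF_*(Y)$ for the
faithfully flat map of affine schemes $U \times_{\cM} \Spec L \to U$.  Its
cohomology is $E(U)_*(Y)$, concentrated in degree~$0$.  When $Y$ is
finite, $- \wedge Y$ commutes with totalization, and the Bousfield--Kan
spectral sequence collapses to an isomorphism
$$
\pi_*(\Otop(U) \wedge Y) \cong E(U)_*(Y) \,.
$$
It is induced by the ring map $\Otop(U) \to P^0(U)$, so it is
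multiplicative, and natural in $U$ and~$Y$.  It extends to all~$Y$ by
passage to filtered colimits.

In particular, the homotopy presheaves of $\Otop$ are quasi-coherent.
They have no higher cohomology on affine schemes, so $\Otop$ satisfies
descent for \'etale (hyper-)covers in~$\cU$, and extends to a sheaf
on~$X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $2(j+1) \le c+d+1$ then $(j+1)!$ is invertible in~$\Lambda$.  By
Lemma~\ref{lem:lift} and Proposition~\ref{prop:vanish}(2) we can lift
$\tilde B$ successively to $\Alg(\cC_j)$ for all of these~$j$.  We then
forget the $\Gamma$-action.  For each later~$j$ we have $2j+2 > c+d+1$, so
the obstruction group $\pi_{-2j-2} D_j(B)$ is zero by
Proposition~\ref{prop:vanish}(1).  We get compatible lifts $B_j$ for
all~$j$, hence a lift~$B_\infty$, and Proposition~\ref{prop:tot} applies.

For the last assertion it suffices to show that we may take $c = d$.
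Push-forward to the coarse space~$Z$ is exact on quasi-coherent sheaves,
by tameness \cite[Lem.~2.3.4]{AV02}.  The scheme~$Z$ is flat
over~$\Lambda$.  By taking a projective closure and blowing up the
boundary we embed it in a flat projective $\Lambda$-scheme~$\bar Z$, with
$d$-dimensional fibers, as the complement of a Cartier divisor.  The
inclusion is then affine, and quasi-coherent sheaves on~$\bar Z$ have no
cohomology above the fiber dimension.
\end{proof}

\begin{proposition} \label{prop:preferred}
Let $e = \lfloor (c+d)/2 \rfloor$, and suppose that $(e+1)!$ is invertible
in~$\Lambda$.  Then $\tilde B$ has an essentially unique lift to
$\Alg(\cC_e)$, and the underlying diagram~$B_e$ has a unique lift to
$\Alg(\cC_\infty)$, up to equivalence.  For each $\gamma \in \Gamma$ the
resulting sheaf of ring spectra has an automorphism $\psi^\gamma$ that
acts on $\pi_{2t} \Otop$ as multiplication by~$\gamma^t$.
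\end{proposition}

\begin{proof}
The first claim follows from Lemma~\ref{lem:lift} and
Proposition~\ref{prop:vanish}(2).  For $j > e$ the space of lifts of a
given $B_{j-1}$ is nonempty, and has $\pi_k \cong \pi_{k-2j-1} D_j(B)$.  By
Proposition~\ref{prop:vanish}(1) it is connected, and it is simply
connected for $j > e+1$.  Hence the space of lifts of~$B_e$ to
$\Alg(\cC_\infty)$ is connected.  It follows that each automorphism
of~$B_e$ lifts to~$B_\infty$, including those given by the action
of~$\Gamma$.
\end{proof}

\section{Calabi--Yau hypersurfaces}
\label{sec:cy}

\subsection{Logarithms}
Let $V$ be the affine space over~$\bZ_{(p)}$ of forms~$f$ of degree $N+1$
in $y_0, \dots, y_N$.  For a polynomial~$a$, let $\langle a \rangle_n$
denote its coefficient of $(y_0 \cdots y_N)^{n-1}$.  By Stienstra
\cite[Thm.~1]{Sti87}, the Artin--Mazur formal group of the family of
hypersurfaces $f = 0$ has a coordinate with logarithm
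$$
\sum_{n\ge1} \langle f^{n-1} \rangle_n \frac{z^n}{n} \,.
$$
Let $\ell_s = p^{-s} \langle f^{p^s-1} \rangle_{p^s}$ be the coefficient
of~$z^{p^s}$.  In this section the~$v_s$ denote the Hazewinkel generators,
given by
\begin{equation} \label{eq:haz}
p \ell_s = v_s + \sum_{i=1}^{s-1} \ell_i v_{s-i}^{p^i} \,.
\end{equation}
Each $v_s$ is a polynomial function on~$V$, with coefficients
in~$\bZ_{(p)}$, and is homogeneous of degree $p^s - 1$.

Let $k$ be a perfect field of characteristic $p\ge5$, with ring of Witt
vectors $W(k)$.

\begin{lemma} \label{lem:estimates}
Suppose that the reduction of $f \in V(W(k))$ has finite height~$h$.  Then
the following hold at~$f$.
\begin{enumerate}
\item $\ell_s \in W(k)$ for $1 \le s < h$.
\item $p \, d\ell_s \equiv dv_s \bmod p$ for $1 \le s \le h$.
\item $(p^r/r!) \, \partial \ell_s \in p W(k)$ for $1 \le s < h$ and each
partial derivative~$\partial$ of order $r\ge2$.
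\end{enumerate}
\end{lemma}

\begin{proof}
Adjoin $\varpi$ with $\varpi^{p-1} = p$, and evaluate all functions at
$f + \varpi t$, to get polynomials in the coordinates of $t \in V$.  For
$i < h$ the polynomial~$v_i$ is divisible by~$\varpi$, so $v_i^p$ is
divisible by~$p \varpi$.  Induction on~$s$ in~\eqref{eq:haz} now shows
that
$$
p \ell_s(f + \varpi t) \equiv v_s(f + \varpi t) \bmod \varpi^2
$$
for $s \le h$, and that $p \ell_s(f + \varpi t)$ is divisible by~$\varpi$
for $s < h$.  An element of $W(k)[1/p]$ with positive valuation lies in
$pW(k)$, so the constant and linear terms give (1) and~(2).  The terms of
degree~$r$ show that $\partial \ell_s$ has $p$-adic valuation at least
$-1 - (r-1)/(p-1)$.  The valuation of~$r!$ is at most $(r-1)/(p-1)$.
Hence the expression in~(3) has valuation at least
$(r-1)(p-3)/(p-1) > 0$.
\end{proof}

\subsection{The height strata}
The expansion in the next proof is of the kind used by Dwork.  A closely
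related operator occurs in the height criterion of \cite{KTY}.

\begin{proposition} \label{prop:cyregular}
If $\bar f \in V(k)$ has finite height~$h$, then $dv_1, \dots, dv_{h-1}$
are linearly independent at~$\bar f$.
\end{proposition}

\begin{proof}
Let $\xi_s \colon V(k) \to k$ be the differential of~$v_s$ at~$\bar f$.
Choose a lift $f \in V(W(k))$, let $f^\varphi$ be obtained by applying
the Frobenius to its coefficients, and write
$f^p = f^\varphi(y_0^p, \dots, y_N^p) + p \Delta$.  Let $C$ be the linear
operator that takes $(y_0 \cdots y_N)^{p-1} y^{p\alpha}$ to~$y^\alpha$ and
all other monomials to zero.  For $a \in V(W(k))$ the polynomial
$$
a_r = C(a f^{p-2} \Delta^r)
$$
is a form of degree $r(N+1)$.  Let $n = p^s$, with $1 \le s < h$.
Expanding $f^{pn-2} = f^{p-2} (f^p)^{n-1}$ we obtain
\begin{equation} \label{eq:expand}
\langle a f^{pn-2} \rangle_{pn}
= \sum_{r=0}^{n-1} p^r \binom{n-1}{r}
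	\langle a_r (f^\varphi)^{n-1-r} \rangle_n \,.
\end{equation}

The left hand side is $n/(pn-1)$ times the value on~$a$ of
$p \, d\ell_{s+1}$ at~$f$.  Each monomial in~$a_r$ is a product of $r$
monomials $b_1, \dots, b_r$ of degree $N+1$, and
$$
n \, \partial_{b_1} \cdots \partial_{b_r} \ell_s (f^\varphi)
= r! \binom{n-1}{r} \langle b_1 \cdots b_r (f^\varphi)^{n-1-r} \rangle_n \,.
$$
We divide~\eqref{eq:expand} by~$n$ and apply Lemma~\ref{lem:estimates} at
$f$ and at~$f^\varphi$, whose reductions have the same height.  The terms
with $r\ge2$ vanish modulo~$p$, and what remains is
$$
- \xi_{s+1}(a) = \ell_s(f^\varphi) \, a_0 + \xi_s^\varphi(a_1)
$$
in~$k$.  Here $a_0 = \langle a f^{p-2} \rangle_p = -\xi_1(a)$ in~$k$.
Let $\Theta$ be the Frobenius-semilinear operator on linear forms given by
$(\Theta \xi)(a) = \xi^\varphi(a_1)$.  We have shown that
\begin{equation} \label{eq:recursion}
\xi_{s+1} + \Theta \xi_s \in k \, \xi_1
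\qquad\text{for $1 \le s < h$.}
\end{equation}

Suppose that for some $s < h$ the form $\xi_s$ lies in the span~$T$ of
$\xi_1, \dots, \xi_{s-1}$.  By~\eqref{eq:recursion}, $T$ is then stable
under~$\Theta$ and contains all of $\xi_1, \dots, \xi_h$.  But Euler's
formula gives $\xi_i(\bar f) = -v_i(\bar f)$.  Hence each form in~$T$
vanishes on~$\bar f$, while $\xi_h$ does not.  This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cy}]
The stack of smooth hypersurfaces of degree $N+1$ in~$\bP^N$ is the
quotient of an affine open subscheme of $\bP(V)$ by $PGL_{N+1}$.  It is
smooth of relative dimension~$d$, it is separated and Deligne--Mumford
\cite{Ben13}, and its coarse space is affine of finite type \cite{Ses77}.
The stack~$\cH$ is open in it, so has a quasi-projective coarse space.  An
open subscheme of~$V$ is a smooth cover of~$\cH$, and $p > d \ge 19$, so
$\cH \to \cM$ is regular by Proposition~\ref{prop:cyregular}.

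It remains to check that $\cH$ is tame.  An automorphism of order~$p$ over
an algebraically closed field of characteristic~$p$ is represented by a
unipotent matrix $u \ne 1$ that fixes the form~$f$.  Let
$u^t = \sum_{i=0}^N \binom{t}{i} (u-1)^i$.  Then $f \circ u^t - f$ is a
polynomial in~$t$, of degree at most $N(N+1) < d < p$, that vanishes
on~$\bF_p$.  It is therefore zero, and the hypersurface has infinitely
many projective automorphisms, which is impossible.  Now
Theorem~\ref{thm:main} applies.
\end{proof}

\section{Non-realizable families}
\label{sec:non}

\begin{remark} \label{rem:Einfty}
Let $X$ be a smooth projective curve of genus at least~$2$
over~$\bZ_{(p)}$, with the multiplicative formal group.  It has an
associative realization, by Theorem~\ref{thm:main}.  It has no $E_\infty$
realization, for a well-known reason.  The power operation~$\psi$ for
$K(1)$-local $E_\infty$ ring spectra \cite{Hop14} would lift the
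Frobenius~$\Phi$ to the $p$-completion of~$X$.  Then $d\psi/p$ would be a
nonzero map $\Phi^* \Omega^1 \to \Omega^1$ on the special fiber, which is
excluded by degree.
\end{remark}

The obstruction in the associative case comes from a failure of
Hodge--de Rham degeneration.  The link between degeneration and lifts to
ring spectra is due to Mathew \cite{Mat20} and Devalapurkar \cite{Dev},
and Proposition~\ref{prop:nolift} follows their method.  From now on
$p\ge5$.

\subsection{Petrov's variety}
Petrov \cite{Pet} constructed a smooth projective scheme of relative
dimension $p+1$ over $W(\bar\bF_p)$ whose special fiber has a
non-degenerate Hodge--de Rham spectral sequence.  By Greenberg's
approximation theorem \cite{Gre66}, applied to a Hilbert scheme, the same
special fiber lifts to the strict henselization of~$\bZ_{(p)}$, and this
lift descends to an \'etale $\bZ_{(p)}$-algebra.  We obtain a smooth
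quasi-projective $\bZ_{(p)}$-scheme~$Z$ of relative dimension $p+1$, such
that $Z_0 = Z \otimes \bF_p$ is projective and has a non-degenerate
Hodge--de Rham spectral sequence.

\begin{lemma} \label{lem:a}
The Frobenius map
$H^{p+1}(Z_0, \cO) \to H^{p+1}(Z_0, \tau^{\le p} \Omega^\bullet)$ has a
nonzero class~$a$ in its kernel.
\end{lemma}

\begin{proof}
By counting dimensions, the conjugate spectral sequence with
$E_2^{s,t} = H^s(Z_0, \Omega^t)$ does not degenerate.  Since $Z_0$ lifts
modulo~$p^2$, a theorem of Drinfeld splits its de Rham complex into $p$
summands, each with cohomology sheaves in a single residue class of
degrees modulo~$p$, see \cite{LM24}.  The only possible differentials are
therefore
$$
d_{p+1} \colon H^0(\Omega^p) \to H^{p+1}(\cO)
\qquad\text{and}\qquad
d_{p+1} \colon H^0(\Omega^{p+1}) \to H^{p+1}(\Omega^1) \,.
$$
If the second is nonzero on~$\beta$, then by Serre duality there is an
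$\alpha \in H^0(\Omega^p)$ with $\alpha \cdot d_{p+1} \beta \ne 0$.  Since
$\alpha\beta = 0$, the Leibniz rule gives $d_{p+1} \alpha \ne 0$.  So the
first differential is nonzero in any case, and we take $a$ in its image.
\end{proof}

We write $\pi_* THH(\bF_p) = \bF_p[\mu]$, with $|\mu| = 2$, and use the
following results from \cite[Thm.~1.12, Cor.~8.18, \S9.4]{BMS19}.  The
spectrum $THH(Z_0)$ has a complete multiplicative filtration $\Fil^i$,
for $i\ge0$, with
$$
\pi_n \gr^i \cong H^{2i-n}(Z_0, \tau^{\le i} \Omega^\bullet) \,.
$$
Multiplication by~$\mu$ raises the filtration by one and induces, up to a
unit, the canonical maps $\tau^{\le i} \to \tau^{\le i+1}$.  The units
$\gamma \in \bZ_p^\times$ act by filtered ring maps~$\psi^\gamma$, through
their action on the $p$-completed circle, and $\psi^\gamma = \gamma^i$ on
$\pi_* \gr^i$.

\begin{lemma} \label{lem:torsion}
The image of~$a$ in $\pi_{-p-1} THH(Z_0)$ is not divisible by~$\mu$, and
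is annihilated by~$\mu^p$.
\end{lemma}

\begin{proof}
The map of sheaves $\cO \to THH(\cO)$ has a retraction, so the image
of~$a$ is nonzero.  It is fixed by the~$\psi^\gamma$, and it lies in the
lowest nonzero homotopy group, so is not divisible by~$\mu$.

The class $\mu^p a \in \pi_{p-1} \Fil^p$ maps to zero in
$\pi_{p-1} \gr^p$, by Lemma~\ref{lem:a}.  Hence it comes from
$\pi_{p-1} \Fil^{p+1}$.  This group has a finite filtration by
subquotients of the $\pi_{p-1} \gr^i$ with $i > p$ and
$2i - p + 1 \le 2p+2$, that is, with $0 < i-p \le (p+1)/2$.  It is
therefore annihilated by the product of the operators
$\psi^\gamma - \gamma^i$ for these~$i$.  On $\mu^p a$ this product acts as
the product of the scalars $\gamma^p - \gamma^i$.  If $\gamma$ is a
primitive root modulo~$p$ these are units, since $(p+1)/2 < p-1$.
\end{proof}

\subsection{Lifts to the Adams summand}
Let $\ell$ be the connective $p$-local Adams summand.  By \cite{MS93} it
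is an $E_\infty$ ring spectrum, and in degrees below $2p^2-1$ the algebra
$\pi_* THH(\ell; \bF_p)$ is exterior on one class of degree $2p-1$.

\begin{proposition} \label{prop:nolift}
There is no presheaf $R$ of associative $\ell$-algebras on the affine open
subschemes $U \subset Z$ such that $R(U) \wedge_\ell \bF_p$ is discrete and
naturally isomorphic to the ring $\cO(U)/p$.
\end{proposition}

\begin{proof}
Let $T = THH(\bF_p/\ell) \simeq THH(\bF_p) \wedge_{THH(\ell; \bF_p)} \bF_p$.
In total degrees below $2p^2-1$, the K\"unneth spectral sequence for
$\pi_* T$ begins with the tensor product of $\bF_p[\mu]$ and a divided
power algebra on a class of degree~$2p$.  This is concentrated in even
degrees, so $\mu^p \ne 0$ in $\pi_* T$.

Let $M = THH(Z_0)$.  It is bounded below, and $M/\mu = HH(Z_0/\bF_p)$ has
finite total homotopy, since $Z_0$ is smooth and proper.  Hence $M$ is a
finite sum of shifted copies of $THH(\bF_p)$ and of modules
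$THH(\bF_p)/\mu^r$.  By Lemma~\ref{lem:torsion}, at least one summand has
$r \le p$.  Write $\chi(-)$ for the Poincar\'e series, in a variable~$x$,
of the homotopy groups.  We have
$\chi(T/\mu^r) \le (1 + x^{2r+1}) \chi(T)$ coefficientwise, with equality
only if $\mu^r = 0$ in $\pi_* T$.  Summing over the summands of~$M$ we
conclude that
\begin{equation} \label{eq:poincare}
\chi(M \wedge_{THH(\bF_p)} T) \ne \chi(HH(Z_0/\bF_p)) \cdot \chi(T) \,.
\end{equation}

If $R$ existed, then for $R_0 = \cO(U)/p$ there would be natural
equivalences
\begin{align*}
THH(R_0) \wedge_{THH(\bF_p)} T &\simeq THH(R_0/\ell) \\
&\simeq THH(R(U)/\ell) \wedge_\ell T
\simeq HH(R_0/\bF_p) \wedge_{\bF_p} T \,.
\end{align*}
Taking the limit over the intersections in a finite affine cover of~$Z$
would give $M \wedge_{THH(\bF_p)} T \simeq HH(Z_0/\bF_p) \wedge_{\bF_p} T$,
contradicting~\eqref{eq:poincare}.
\end{proof}

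\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The formal group law over~$\bZ_{(p)}$ with logarithm
$\sum_{i\ge0} z^{p^i}/p^i$ has height one.  The group scheme~$G$ of
$(p-1)$-th roots of unity acts on it by scaling~$z$, so it descends to a
formal group over $X = Z \times BG$.  This stack is smooth, separated and
tame, with coarse space~$Z$, and $X \to \cM$ is regular because the height
is one.

Suppose that $\Otop$ is an associative realization, and let
$E(1) = \ell[v_1^{-1}]$.  For an affine open $U \subset Z$, viewed as
\'etale over~$X$, we have
$$
E(U)_*(Y) = \cO(U)[u^{\pm1}] \otimes_{E(1)_*} E(1)_*(Y) \,,
$$
where $v_1 = u^{p-1}$ and $G$ acts by scaling~$u$.  Let
$R'(U) = \Otop(U \times BG)$.  Since $G$ has no higher cohomology, descent
along $U \to U \times BG$ shows that $R'(U)$ represents the multiplicative
homology theory $\cO(U) \otimes E(1)_*(-)$, first on finite spectra and
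then in general.  Hence $E(1) \wedge R'(U)$ is a presheaf of associative
$E(1)$-algebras, with homotopy rings
$$
(\cO(U) \otimes Q)[v_1^{\pm1}] \,, \qquad Q = E(1)_0 E(1) \,.
$$
The ring~$Q$ is torsion-free, and
$Q/p \cong \bF_p[t_i \mid i\ge1]/(t_i^p - t_i)$ by \cite[\S6.1]{Rav86}.
So if $\mathfrak{m}$ is a maximal ideal that contains~$p$, then
$Q_{\mathfrak{m}}/p = \bF_p$.

Invert the central elements $Q \setminus \mathfrak{m}$ in
$E(1) \wedge R'(U)$, as in \cite[\S7.2.3]{HA}, and pass to the connective
cover.  Both steps are functorial.  The result is a presheaf~$R$ of
associative $\ell$-algebras with
$\pi_* R(U) = (\cO(U) \otimes Q_{\mathfrak{m}})[v_1]$.  The sequence
$(p, v_1)$ acts regularly, so $R(U) \wedge_\ell \bF_p$ is the discrete ring
$\cO(U)/p$.  This contradicts Proposition~\ref{prop:nolift}.
\end{proof}

\end{document}
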